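\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{quoted}[lemma]{Theorem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\TT}{\mathcal T}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rd}{\operatorname{rd}}
\numberwithin{equation}{section}

\title{\Large The number of monogenic fields of bounded discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using Vojta's height inequality, whose proof was recently announced by
OpenAI, we show that for every $n\geq3$ the number of monogenic fields of
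degree $n$ and absolute discriminant at most $X$ is asymptotic to an
explicit constant times $X^{1/2+1/n}$. This proves a conjecture of
Bhargava, Shankar, and Wang. It follows that in every degree $n\geq3$,
almost no number field has a power integral basis. We also count all monic
integer polynomials of degree $n$ by discriminant, up to translation, with
a power-saving error term.

The proof bounds the number of integer solutions of a system of polynomial
inequalities by the number of short integral tangent vectors. In our case
these vectors lie in the ring defined by the derivative of the polynomial,
and we count them by comparing this ring with its trace dual.
\end{abstract}

\section{Introduction}

A number field $K$ is \emph{monogenic} if $\OK=\Z[\theta]$ for some
$\theta$. Our main result counts these fields by absolute discriminant
$D_K$.

\begin{theorem}\label{thm:fields}
Let $n\geq3$. The number of isomorphism classes of monogenic fields $K$ of
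degree $n$ with $D_K\leq X$ is asymptotic to
\[
 \frac{nC_n}{2\zeta(2)}\,X^{1/2+1/n},
\]
where $C_n$ is the volume, which is finite, of the region
\[
 \{(b_2,\ldots,b_n)\in\R^{n-1}:
       |\Disc(x^n+b_2x^{n-2}+\cdots+b_n)|\leq1\}.
\]
\end{theorem}

Bhargava, Shankar, and Wang \cite{BSW1} proved the lower bound
$\gg X^{1/2+1/n}$ and conjectured that its exponent is optimal.
Theorem~\ref{thm:fields} confirms this, with the constant that their sieve
predicts. For general $n$, the only earlier upper bounds known to us are
those for all fields of degree $n$, such as the bound
$X^{O((\log n)^2)}$ of Lemke Oliver and Thorne \cite{LOT}.

All four theorems of this introduction depend on the empty-boundary case of
Vojta's conjecture \cite{Vojta}, stated as Theorem~\ref{thm:vojta} below. A
proof of the conjecture, accompanied by a Lean formalization, was announced
by OpenAI \cite{OpenAI} in December 2026. We use it as a black box and have
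not checked its proof. Without that work, our results are conditional on
Vojta's conjecture.

It is a folklore conjecture that monogenic fields have density zero in each
degree $n\geq3$. Alp\"oge, Bhargava, and Shnidman \cite{ABS} discuss this
expectation and prove that a positive proportion of cubic fields fail to be
monogenic for no local reason. We obtain the conjecture in a stronger form.

\begin{theorem}\label{thm:index}
Let $n\geq3$ and $0\leq\eta<1/((n-1)(n+2))$. When the fields $K$ of degree
$n$ are ordered by $D_K$, a density one set of them satisfy
\[
 [\OK:\Z[\theta]]>D_K^{\eta}
\]
for every integral generator $\theta$. In particular, the monogenic fields
have density zero.
\end{theorem}

Both theorems come from a count of polynomials. By a \emph{class} we mean a
set $\{f(x+a):a\in\Z\}$, where $f\in\Z[x]$ is monic of degree $n$ with
nonzero discriminant. Gy\H{o}ry \cite{Gyory} proved that finitely many
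classes have a given discriminant; see \cite{EG} for the later history.

\begin{theorem}\label{thm:polys}
Let $n\geq3$ and $\delta=4/(n(n-1)(n^2+n-4))$. The number of classes with
$|\Disc f|\leq X$ is
\[
 nC_nX^{1/2+1/n}+O_{n,\epsilon}\bigl(X^{1/2+1/n-\delta+\epsilon}\bigr).
\]
\end{theorem}

For $n=3$ this counts the equations $y^2=f(x)$ by discriminant, and is a
close relative of the conjecture of Brumer and McGuinness \cite{BM}.
Vojta's conjecture has recently been applied to counting elliptic curves in
\cite{Cond}, and our main concern is the case $n\geq4$.

The difficulty is that a polynomial with large coefficients can have a
small discriminant, if its roots are clustered. For
$f=x^n+a_1x^{n-1}+\cdots+a_n$, write
\[
 f(x-a_1/n)=x^n+b_2x^{n-2}+\cdots+b_n,
 \qquad H(f):=\max_i|b_i|^{1/i}.
\]
Then $H(f)$ depends only on the class of $f$, and is comparable to the
diameter of the set of roots. The main term in Theorem~\ref{thm:polys}
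comes from heights of order $X^{1/(n(n-1))}$. The next theorem controls the
larger heights.

\begin{theorem}\label{thm:tail}
Let $n\geq3$ and $X,Y\geq1$. The number of classes with $|\Disc f|\leq X$
and $H(f)\geq Y$ is
\[
 \ll_{n,\epsilon}X^{1/2+\epsilon}
   \left(\frac{X^{1/(n-1)}}{Y}+X^{1/(2n)}\right).
\]
\end{theorem}

The proof has two steps. The first linearizes the problem. We deduce from
Vojta's inequality that a system of polynomial inequalities has, up to a
factor $X^\epsilon$, no more integer solutions than its linearization at
some solution. For this we apply the inequality to the Zariski closure of a
set of long tuples of solutions. The use of Vojta's conjecture on blowups
to separate rational points goes back to Silverman \cite{Silverman} and
McKinnon \cite{McKinnon}, and the use of fiber powers to Caporaso, Harris,
and Mazur \cite{CHM}. Vojta's inequality is also applied on large powers in
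\cite{Cond} and by Zhang and Zhang \cite{ZZ}.

The second step counts the solutions of the linearized problem. They are
short vectors in $\Z[x]/(f')$. If the dual lattice has no short vectors,
their number is given by a volume. If it has, we multiply the two kinds of
short vectors together and obtain short vectors of the inverse different.
This is the proof of Clifford's theorem, whose analogue for number fields
is due to Groenewegen \cite{Groenewegen}. Bhargava and Vemulapalli
\cite{BV} use the same duality between the successive minima of a ring and
of its inverse different to construct small defining polynomials.

In Section~\ref{sec:vojta} we state Vojta's inequality and prove the
linearization principle. Section~\ref{sec:critical} counts the tangent
vectors, and Section~\ref{sec:tail} deduces Theorem~\ref{thm:tail}.
Theorems~\ref{thm:fields}--\ref{thm:polys} are proved in
Section~\ref{sec:asymptotic}.

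\section{Vojta's inequality and tangent vectors}\label{sec:vojta}

We fix $n\geq3$. Implied constants may depend on $n$ and $\epsilon$.

Let $L$ be a lattice of bounded rank $s$ spanning a real normed space. Write
$\lambda_i(L)$ for its successive minima, $N(L)$ for the number of its
points in the closed unit ball, and $v(L)$ for the volume of that ball
divided by the covolume of $L$. The dual lattice $L^*$ carries the dual
norm. We use the standard estimates
\begin{equation}\label{eq:minima}
 \lambda_i(L)\lambda_{s+1-i}(L^*)\asymp1,\quad
 v(L)\asymp\prod_i\lambda_i(L)^{-1},\quad
 N(L)\asymp\prod_i\max\{1,\lambda_i(L)^{-1}\};
\end{equation}
see \cite[Chapter~VIII]{Cassels}, and \cite[Section~2]{BV} for a short proof
of the first. In particular, a ball of radius $R\geq1$ contains
$O(R^sN(L))$ lattice points. We also obtain the Riemann--Roch estimate of
Gillet and Soul\'e \cite{GS}:
\begin{equation}\label{eq:RR}
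 N(L)\asymp v(L)\,N(L^*).
\end{equation}

Let $\rd(E)$ denote the root discriminant of a number field $E$. Heights
$h$ are absolute and logarithmic. The following is the empty-boundary case
over $\Q$ of \cite[Theorem~A]{OpenAI}, as quoted in
\cite[Theorem~$\mathrm V_0$]{ZZ}.

\begin{quoted}[Vojta's inequality]\label{thm:vojta}
Let $V$ be a smooth, projective, geometrically integral variety over $\Q$,
with canonical bundle $K_V$ and an ample line bundle $\mathcal A$. For every
$d\geq1$ and $\epsilon>0$ there is a proper closed subset $Z\subset V$ such
that
\[
 h_{K_V}(P)\leq\log\rd(\Q(P))+\epsilon h_{\mathcal A}(P)+O(1)
\]
for all $P\in V(\overline\Q)\setminus Z$ of degree at most $d$. The implied
constant does not depend on $P$.
\end{quoted}

We first record a familiar consequence of $abc$ type.

\begin{lemma}\label{lem:height}
Every class satisfies $H(f)\ll|\Disc f|^{O(1)}$.
\end{lemma}

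\begin{proof}
Put $\Delta=|\Disc f|$. For distinct roots $\theta_i,\theta_j,\theta_k$ of
$f$, let $\lambda=(\theta_i-\theta_j)/(\theta_i-\theta_k)$. Both $\lambda$
and $1-\lambda$ are units away from $\Delta$. The point
$P=(\lambda^{1/4}:(1-\lambda)^{1/4}:1)$ of the curve $x^4+y^4=z^4$ therefore
generates a field of bounded degree that is unramified away from $2\Delta$.
Hence $\rd(\Q(P))\ll\Delta$. The canonical bundle of this curve is
$\mathcal O(1)$, so Theorem~\ref{thm:vojta} gives
$h(\lambda)\ll\log 2\Delta$.

Up to sign, every ratio of two root differences is a product of at most two
such $\lambda$. All these ratios thus have absolute value
$\ll\Delta^{O(1)}$. Since $|\theta_i-\theta_j|^{n(n-1)}$ is $\Delta$ times a
product of their absolute values, the lemma follows.
\end{proof}

Let $X\geq2$ and $A\geq1$ be integers. A \emph{system of complexity $A$ at
scale $X$} is a list of at most $A$ polynomials
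$\phi_i\in\Q[y_1,\ldots,y_s]$, with $s\leq A$, whose degrees are at most $A$
and whose coefficients have numerators and denominators of absolute value at
most $X^A$. We always append the polynomials $y_l/X^A$ to the list. A
\emph{solution} is a point $y\in\Z^s$ with $|\phi_i(y)|\leq1$ for all $i$.
Its \emph{tangent lattice} $T_y$ is $\Z^s$ with the norm
\[
 \|u\|_y=\max_i\Bigl|\sum_l\frac{\partial\phi_i}{\partial y_l}(y)\,u_l\Bigr|.
\]

\begin{lemma}\label{lem:rigid}
For every $\epsilon>0$, a system of complexity $A$ at scale $X$ has
$O_{A,\epsilon}(1)$ solutions $y$ with $\lambda_1(T_y)>X^\epsilon$.
\end{lemma}

\begin{proof}
Suppose not. There is then a sequence of systems, indexed by $\nu$, whose
sets $S_\nu$ of such solutions have sizes tending to infinity. Necessarily
$X_\nu\to\infty$. Passing to a subsequence, we may assume that $s$ is
constant, that the number of values of one fixed coordinate on $S_\nu$ tends
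to infinity, and that the $\nu$th system consists of the polynomials
$\Phi_i(t_\nu,y)$ for fixed rational functions $\Phi_i$. Here
$t_\nu\in\Z^a$ lists the numerators and denominators of the coefficients.
Choose an integer $M$ with
\begin{equation}\label{eq:M}
 \epsilon(M-a)>2Aa+1.
\end{equation}

Let $\mathcal P\subset\Z^{a+sM}$ be the set of all points
$(t_\nu,y^{(1)},\ldots,y^{(M)})$ with $y^{(j)}\in S_\nu$, as $\nu$ varies.
Its projection to a suitable set of $M$ coordinates contains arbitrarily
large grids, and so is Zariski dense. The Zariski closure of $\mathcal P$
therefore has an irreducible component $V_0$ of dimension $m\geq M$. The
rational points $\mathcal P\cap V_0$ are dense in $V_0$, so $V_0$ is
geometrically integral. By resolution of singularities, there is a smooth
projective model $V$ of $V_0$ over $\Q$ on which all the coordinates, and
all the functions
\[
 \psi_{ij}=\Phi_i(t,y^{(j)}),
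\]
extend to morphisms to $\mathbb P^1$. For the rest of the proof, implied
constants may depend on $V$.

Let $P\in\mathcal P\cap V_0$ come from the index $\nu$, and write $X=X_\nu$.
Outside a proper closed subset, $V$ is isomorphic to $V_0$ and
$h_{\mathcal A}(P)\ll\log X$. Applying Theorem~\ref{thm:vojta} with $d=1$
and a sufficiently small parameter, we obtain
\begin{equation}\label{eq:upper}
 h_{K_V}(P)\leq\log X+O(1)
\end{equation}
outside a larger proper closed subset. Each $\nu$ contributes finitely many
points, so \eqref{eq:upper} holds for points with $X$ arbitrarily large.

To bound this height from below, put a norm on the cotangent bundle at each
place $p\leq\infty$. At almost all primes we use a smooth projective
integral model, and at the other places any continuous norm. For every
nonzero rational $m$-form $\Omega$ at $P$,
\begin{equation}\label{eq:height}
 h_{K_V}(P)=-\sum_{p\leq\infty}\log\|\Omega\|_p+O(1).
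\end{equation}
If $g:V\to\mathbb P^1$ is one of our finitely many morphisms, then
\[
 \|dg(P)\|_p\leq\kappa_p\max\{1,|g(P)|_p\}^2,
\]
with constants $\kappa_p$ that equal $1$ for almost all $p$. Indeed, $g$
extends to the integral model at almost all primes, and at the other places
its derivative is bounded by compactness. It follows that the differentials
of the coordinates have norm at most $\kappa_p$ at each prime $p$, and that
\[
 \|dt_k\|_\infty\ll X^{2A},\qquad \|d\psi_{ij}\|_\infty\ll1.
\]

Fix $j$, and put $y=y^{(j)}$. By \eqref{eq:minima}, the lattice $T_y^*$
contains $s$ independent vectors of norm $O(X^{-\epsilon})$. Each is an
integral linear form which is also a real combination of the gradients of
the $\phi_i$ at $y$, with coefficients $O(X^{-\epsilon})$. Evaluate these
forms on $(dy^{(j)}_1,\ldots,dy^{(j)}_s)$ to get cotangent vectors
$\omega_{j1},\ldots,\omega_{js}$ at $P$. They are integer combinations of
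the differentials of the coordinates. Modulo the real span of the $dt_k$,
they are combinations of the $d\psi_{ij}$ with coefficients
$O(X^{-\epsilon})$.

The $dt_k$ and the $\omega_{jl}$ together span the cotangent space of $V$ at
$P$. Choose a maximal independent set of the $dt_k$, complete it to a basis
with some of the $\omega_{jl}$, and let $\Omega$ be the wedge product of this
basis. At least $M-a$ of the $\omega_{jl}$ occur, and changing them by
combinations of the $dt_k$ does not change $\Omega$. Therefore
\[
 \|\Omega\|_\infty\ll X^{2Aa-\epsilon(M-a)},\qquad
 \prod_{p<\infty}\|\Omega\|_p\ll1.
\]
By \eqref{eq:M} and \eqref{eq:height}, this contradicts \eqref{eq:upper} for
large $X$.
\end{proof}

Short tangent vectors can always be removed by a congruence condition. This
gives the linearization principle.

\begin{proposition}\label{prop:linearize}
Let $S$ be a nonempty set of solutions of a system of complexity $A$ at
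scale $X$. Then
\[
 |S|\ll_{A,\epsilon}X^\epsilon\max_{y\in S}N(T_y).
\]
\end{proposition}

\begin{proof}
We may assume that $\epsilon<1$. Let $N$ be the maximum on the right, so
that $N\leq(3X^A)^s$. Call $u\in\Z^s$ \emph{short at $y$} if
$0<\|u\|_y\leq X^\epsilon$. Choose a prime $q\asymp X^{s\epsilon}N$ such that
at most $q/2$ vectors are short at any $y\in S$. A short vector cannot be of
the form $qu$, since $u,2u,\ldots,qu$ would then all be short.

A random linear form $\ell:\Z^s\to\Z/q\Z$ thus vanishes on a given short
vector with probability $1/q$. Hence there is an $\ell$ such that, for at
least half of the $y\in S$, no vector of $\ker\ell$ is short at $y$. At least
$|S|/(2q)$ of these $y$ lie in one coset $y_0+\ker\ell$.

Write the points of this coset as $y=y_0+Uz$ with $z\in\Z^s$, where $y_0$
and the integer matrix $U$ have entries of absolute value at most $q$. In
the variables $z$ we obtain a system of complexity $O_A(1)$ at scale $X$. At
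each of our $|S|/(2q)$ solutions, its tangent lattice has first minimum
greater than $X^\epsilon$. Lemma~\ref{lem:rigid} gives
$|S|\ll q\ll X^{s\epsilon}N$, and we replace $\epsilon$ by $\epsilon/s$.
\end{proof}

\section{Bounds from the critical points}\label{sec:critical}

In this section $X\geq2$, and $f$ is a polynomial satisfying
\begin{equation}\label{eq:standard}
 f=x^n+a_2x^{n-2}+\cdots+a_n\in\Z[x],\qquad f'\in n\Z[x],\qquad
 0<|\Disc f|\leq X.
\end{equation}
Let $\xi_1,\ldots,\xi_{n-1}$ be the roots of $f'$, listed with multiplicity.
They are algebraic integers. Let $r_j$ be the distance from $\xi_j$ to the
nearest root of $f$, and put
\[
 D_j=\{z\in\C:|z-\xi_j|\leq r_j\},\quad c_j=|f(\xi_j)|,\quad
 \rho_{ij}=\max\{|\xi_i-\xi_j|,r_i,r_j\}.
\]
By Lemma~\ref{lem:height}, and since $f(\xi_j)$ is a nonzero algebraic
integer, the numbers $c_j$, $r_j$, and $\rho_{ij}$ lie between $X^{-O(1)}$
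and $X^{O(1)}$.

Every root of $f$ is at distance at least $r_j$ from $\xi_j$, and some root
is at distance $\gg H(f)$. Together with the usual formula for the
discriminant, this gives
\begin{equation}\label{eq:values}
 c_j\geq r_j^n,\qquad c_j\gg r_j^{n-1}H(f),\qquad
 \prod_jc_j=n^{-n}|\Disc f|\leq X.
\end{equation}
We have $|f|\leq3^nc_j$ on the disc of radius $2r_j$ about $\xi_j$, and $f$
has a zero in $D_j$. Hence $\sup_{D_j}|f'|\asymp c_j/r_j$. On the other hand,
$\sup_{D_j}|x-\xi_i|\asymp\rho_{ij}$, because $|r_i-r_j|\leq|\xi_i-\xi_j|$.
For polynomials of bounded degree, the supremum on a disc is multiplicative
up to bounded factors. Therefore
\begin{equation}\label{eq:derivative}
 c_j\asymp r_j\sup_{D_j}|f'|\asymp r_j^2\prod_{i\ne j}\rho_{ij}.
\end{equation}

For disjoint sets of indices $I$ and $I'$, write
\[
 p_I=\prod_{j\in I}(x-\xi_j),\qquad
 \rho(I)=\prod_{\substack{i,j\in I\\ i<j}}\rho_{ij},\qquad
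 \rho(I,I')=\prod_{i\in I,\ j\in I'}\rho_{ij}.
\]
We also write $c(I)=\prod_{j\in I}c_j$, and similarly for other families of
numbers. Call $I$ \emph{rational} if $p_I\in\Z[x]$. If $I$ and $I'$ are
rational and $p_I,p_{I'}$ are coprime, then comparison with nonzero
resultants gives
\begin{equation}\label{eq:resultants}
 c(I)\geq1,\qquad \rho(I,I')\geq1.
\end{equation}

Two critical points may be much closer to each other than to any root of
$f$, and such points must be treated together. Join $i$ to $j$ when
$|\xi_i-\xi_j|\leq\max\{r_i,r_j\}/(4n)$, and call the connected components
\emph{clusters}. If $i$ and $j$ lie in one cluster, then
$r_i\geq\frac34r_j$ and $|\xi_i-\xi_j|\leq r_j/3$. In that case
$c_i\asymp c_j$, $\rho_{ij}\asymp r_j$, and $\rho_{ik}\asymp\rho_{jk}$ for
every $k$. If they lie in different clusters, then
$\rho_{ij}\asymp|\xi_i-\xi_j|$.

Let $I$ be a rational set indexing simple roots of $f'$. By \emph{weights}
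on $I$ we mean numbers $\beta_j$ between $X^{-O(1)}$ and $X^{O(1)}$ such that
$\beta_i\asymp\beta_j$ whenever $i,j$ lie in one cluster or
$\xi_i=\overline{\xi_j}$. We define a norm on $\C[x]/(p_I)$ as follows. For
each cluster $J$ meeting $I$, choose $j\in I\cap J$. Reduce $u$ modulo
$p_{I\cap J}$, expand the remainder in powers of $(x-\xi_j)/r_j$, and divide
its coefficients by $\beta_j$. Let $\|u\|_{I,\beta}$ be the largest absolute
value of the resulting $|I|$ numbers. We write $L(I,\beta)$ for the lattice
$\Z[x]/(p_I)$ with this norm.

In the variable $(x-\xi_j)/r_j$, the roots of $p_{I\cap J}$ lie in the unit
disc. Reduction modulo $p_{I\cap J}$ is therefore a bounded operation on
polynomials of bounded degree, and
\begin{equation}\label{eq:product}
 |u(\xi_j)|\ll\beta_j\|u\|_{I,\beta}\quad(j\in I),\qquad
 \|uu'\|_{I,\beta}\ll\|u\|_{I,\beta}\|u'\|_{I,1}.
\end{equation}
For the same reason, if $I_1\subseteq I$, then $\|\cdot\|_{I_1,\beta}$ is
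comparable to the quotient norm of $\|\cdot\|_{I,\beta}$. Finally,
\begin{equation}\label{eq:volume}
 v(L(I,\beta))\asymp\beta(I)/\rho(I).
\end{equation}
To see this, note that in monomial bases the determinant of
$\C[x]/(p_I)\to\prod_J\C[x]/(p_{I\cap J})$ is, up to sign, the product of the
pairwise resultants of the $p_{I\cap J}$. The change of variable in a factor
of dimension $k$ contributes $r_j^{k(k-1)/2}$. The total determinant thus
has absolute value $\asymp\rho(I)$. Complex conjugation changes the norm by a
bounded factor, so the volume of the real unit ball is comparable to the
square root of the volume of the complex one. This proves
\eqref{eq:volume}.

The next lemma is our version of Clifford's theorem. It allows $p_I$ to be
reducible.

\begin{lemma}\label{lem:clifford}
Let $I$ and $\beta$ be as above. Suppose that for every $j\in I$ there is a
$u\in L(I,\beta)$ with $\|u\|_{I,\beta}\leq1$ and $u(\xi_j)\ne0$. Then $I$ is
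a disjoint union of rational sets $I_1$ and $I_2$, possibly empty, such that
\[
 N(L(I,\beta))\ll X^\epsilon\,\beta(I_1)^{1/2}\,
          \frac{\beta(I_2)}{\rho(I_2)\rho(I_1,I_2)}.
\]
\end{lemma}

\begin{proof}
Put $L=L(I,\beta)$. The trace pairing identifies $L^*$ with the inverse
different $(p_I')^{-1}\Z[x]/(p_I)$, a lattice in $\Q[x]/(p_I)$. Let $I_1$ be
the set of $j$ such that $\phi(\xi_j)\ne0$ for some $\phi\in L^*$ of norm at
most $1$. It is stable under the Galois group, and hence rational. Put
$I_2=I\setminus I_1$. If $I_1$ is empty, then $N(L^*)=1$, and the lemma
follows from \eqref{eq:RR} and \eqref{eq:volume}.

Otherwise, put $L_1=L(I_1,\beta)$ and $\mathcal O=L(I_1,1)$. Every
$\phi\in L^*$ of norm at most $1$ factors through $L_1$, and has bounded norm
in $L_1^*$. Hence
\begin{equation}\label{eq:restrict}
 N(L^*)\ll N(L_1^*).
\end{equation}

Call an element of $\Q[x]/(p_{I_1})$ \emph{regular} if it is nonzero at
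$\xi_j$ for every $j\in I_1$. A suitable bounded integer combination of the
elements in the hypothesis is a regular element $u_0\in L_1$ of bounded
norm. For any $u\in L_1$, one of $u,u+u_0,\ldots,u+nu_0$ is regular. Thus
$L_1$ has $\gg N(L_1)$ regular elements of bounded norm. By the definition of
$I_1$, the same argument gives $\gg N(L_1^*)$ regular elements of bounded
norm in $L_1^*$.

Let $u\in L_1$ and $\phi\in L_1^*$ be such elements. By \eqref{eq:product},
their product $u\phi$ is an element of $\mathcal O^*$ of bounded norm. We
claim that each product arises from $O(X^\epsilon)$ pairs. In each field
factor of $\Q[x]/(p_{I_1})$, the algebraic integer $u$ divides the nonzero
algebraic integer $p_{I_1}'u\phi$. The conjugates of both are at most
$X^{O(1)}$, since $(p_{I_1}'\phi)(\xi_j)$ is the value of the functional
$\phi$ at $p_{I_1}/(x-\xi_j)$. The divisor bound leaves $O(X^\epsilon)$
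choices for the ideal generated by $u$. Each ideal has $O((\log X)^n)$
generators of the required size, because a field of degree less than $n$ has
$O(1)$ units whose conjugates are all at most $2$ in absolute value. Since
$u$ and $u\phi$ determine $\phi$, the claim follows. Consequently,
\begin{equation}\label{eq:multiply}
 N(L_1)N(L_1^*)\ll X^\epsilon N(\mathcal O^*).
\end{equation}

By \eqref{eq:product}, an element of $\mathcal O$ of norm at most $1$ takes
at each $\xi_j$ a value which is an algebraic integer of bounded degree with
bounded conjugates. Hence $N(\mathcal O)\ll1$. Now \eqref{eq:RR} and
\eqref{eq:volume} give
\[
 N(\mathcal O^*)\ll\rho(I_1),\qquad
 N(L_1)\asymp N(L_1^*)\,\beta(I_1)/\rho(I_1).
\]
Substituting in \eqref{eq:multiply}, we find
$N(L_1^*)\ll X^\epsilon\rho(I_1)\beta(I_1)^{-1/2}$. A last application of
\eqref{eq:RR} and \eqref{eq:volume}, together with \eqref{eq:restrict},
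yields
\[
 N(L)\ll X^\epsilon\,\frac{\beta(I)}{\rho(I)}\cdot
                     \frac{\rho(I_1)}{\beta(I_1)^{1/2}}.
\]
This is the stated bound, as $\rho(I)=\rho(I_1)\rho(I_2)\rho(I_1,I_2)$.
\end{proof}

For a constant $\kappa\geq1$, let $\TT_\kappa(f)$ be the set of
$g\in\Z[x]$ of degree at most $n-2$ with the following two properties.
\begin{enumerate}
\item[(i)] For each $j$ there is a $w_j\in\C$ such that
$|g+w_jf'|\leq\kappa c_j$ on $D_j$.
\item[(ii)] At a root of $f'$ of multiplicity $e$, the derivative $g'$
vanishes to order at least $e-1$.
\end{enumerate}
We think of $g$ as a first-order deformation of $f$. Condition (i) says
that near each critical point it preserves the size of $f$, up to a
translation. Condition (ii) says that it preserves the multiplicities of the
critical points.

\begin{proposition}\label{prop:tangent}
For every $f$ satisfying \eqref{eq:standard},
\[
 |\TT_\kappa(f)|\ll_\kappa X^{1/2+\epsilon}
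   \left(\frac{X^{1/(n-1)}}{H(f)}+X^{1/(2n)}\right).
\]
\end{proposition}

\begin{proof}
Let $I_0$ be the set of all $j$ for which $\xi_j$ is a multiple root of
$f'$. We first fix the values of $g$ at these points. Let $\xi$ be one of
them, and put $\gamma=f(\xi)$. By (i), every conjugate of $g(\xi)/\gamma$ is
bounded. Cut the range of one archimedean coordinate of $g(\xi)/\gamma$ into
$O(|\mathrm N\gamma|)$ small pieces, where $\mathrm N$ is the norm from
$\Q(\xi)$. We can do this so that two values of $g(\xi)$ in the same piece
differ by an algebraic integer of absolute norm less than $1$, and hence
coincide. So $g(\xi)$ takes $O(|\mathrm N\gamma|)$ values. Each conjugate of
$\xi$ is counted at least twice in $I_0$. The tuple $(g(\xi_j))_{j\in I_0}$
therefore takes $O(c(I_0)^{1/2})$ values.

By (ii), the difference of two polynomials with the same tuple is divisible
by $p_{I_0}$. If $\TT$ denotes the set of multiples of $p_{I_0}$ in
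$\TT_{2\kappa}(f)$, we conclude that
\begin{equation}\label{eq:multiple}
 |\TT_\kappa(f)|\ll c(I_0)^{1/2}\,|\TT|.
\end{equation}

Let $I$ be the set of $j$ such that $g(\xi_j)\ne0$ for some $g\in\TT$, and
let $I'$ be its complement. Both sets are rational, and $I$ indexes simple
roots of $f'$. Every $g\in\TT$ has the form $p_{I'}u$ with $u\in\Z[x]$ of
degree less than $|I|$. Since $g+w_jf'=p_{I'}(u+nw_jp_I)$, condition (i)
gives
\[
 \sup_{D_j}|u+nw_jp_I|\ll c_j\prod_{i\in I'}\rho_{ij}^{-1}\qquad(j\in I).
\]
Take $\beta_j$ to be a sufficiently large constant times the right side.
These are weights on $I$, and $\|u\|_{I,\beta}\leq1$. By the definition of
$I$, Lemma~\ref{lem:clifford} applies. Let $I=I_1\sqcup I_2$ be the resulting
partition, and let $I_2^c=I_1\cup I'$. Using \eqref{eq:resultants}, we have
\[
 \beta(I_1)\asymp\frac{c(I_1)}{\rho(I_1,I')}\leq c(I_1),\qquad
 \beta(I_2)\asymp\frac{c(I_2)}{\rho(I_2,I')}.
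\]
Moreover, the product of \eqref{eq:derivative} over $j\in I_2$ gives
$c(I_2)\asymp r(I_2)^2\rho(I_2)^2\rho(I_2,I_2^c)$. Hence
\[
 |\TT|\ll X^\epsilon\,
   \frac{c(I_1)^{1/2}c(I_2)}{\rho(I_2)\rho(I_2,I_2^c)}
 \asymp X^\epsilon c(I_1)^{1/2}c(I_2)^{1/2}\,
   \frac{r(I_2)}{\rho(I_2,I_2^c)^{1/2}}.
\]
The indices outside $I_0\cup I_1\cup I_2$ form a rational set, so
$c(I_0)c(I_1)c(I_2)\leq X$ by \eqref{eq:values} and \eqref{eq:resultants}.
With \eqref{eq:multiple}, this gives
\begin{equation}\label{eq:final}
 |\TT_\kappa(f)|\ll X^{1/2+\epsilon}\,
          \frac{r(I_2)}{\rho(I_2,I_2^c)^{1/2}}.
\end{equation}

If $I_2^c$ is empty, then \eqref{eq:values} gives
$r(I_2)\ll X^{1/(n-1)}/H(f)$, as required. Suppose that it is not empty. Then
$\rho(I_2,I_2^c)$ is at least $r(I_2)^{|I_2^c|}$ by definition, and at least
$1$ by \eqref{eq:resultants}. It is therefore at least $r(I_2)$. The fraction
in \eqref{eq:final} is then at most
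\[
 r(I_2)^{1/2}\leq c(I_2)^{1/(2n)}\leq X^{1/(2n)}.\qedhere
\]
\end{proof}

\section{Polynomials of large height and small discriminant}\label{sec:tail}

To combine Propositions~\ref{prop:linearize} and~\ref{prop:tangent}, we need
a system over $\Q$ whose linearization implies (i) and (ii). The critical
points are not rational functions of $f$, so we replace them by rational
approximations and treat these as additional unknowns.

\begin{proof}[Proof of Theorem~$\ref{thm:tail}$]
Replace $f=x^n+a_1x^{n-1}+\cdots+a_n$ by $n^nf((x-a_1)/n)$. The new
polynomial is monic and integral, has no term in $x^{n-1}$, and has
derivative divisible by $n$. It depends only on the class of $f$. It also
determines that class, since a rational difference of algebraic integers is
an integer. The height and discriminant change by constant factors. It is
thus enough to count the polynomials satisfying \eqref{eq:standard} and
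$H(f)\geq Y$, where $X\geq2$ is an integer.

For each such $f$, order its critical points and write
\begin{equation}\label{eq:factor}
 f'=n\prod_{e=1}^{n-1}q_e^{\,e},
\end{equation}
where the $q_e\in\Z[x]$ are monic, squarefree, and pairwise coprime. Let
$R_j$ and $\Gamma_j$ be the integer powers of $2$ with $R_j\leq r_j<2R_j$ and
$\Gamma_j\leq c_j<2\Gamma_j$. There are $O((\log X)^{2n})$ possibilities for
these powers and the degrees of the $q_e$, so we may fix them all.

Let $m_j\in\Z[i]$ be a nearest Gaussian integer to $\xi_j/R_j$. Then
$R_jm_j\in D_j$, and Cauchy's estimate gives
\begin{equation}\label{eq:taylor}
 |R_j^kf^{(k)}(R_jm_j)|\leq\kappa_0\Gamma_j
 \qquad(1\leq j\leq n-1,\ 0\leq k\leq n),
\end{equation}
for an integer $\kappa_0$ depending only on $n$.

We now form a system. Its unknowns are $a_2,\ldots,a_n$, the nonleading
coefficients of the $q_e$, and the real and imaginary parts of the $m_j$.
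Its polynomials are the coefficients of $2(f'-n\prod_e q_e^{\,e})$ and the
real and imaginary parts of $R_j^kf^{(k)}(R_jm_j)/(\kappa_0\Gamma_j)$. By
Lemma~\ref{lem:height}, we may regard it as a system of complexity $O_n(1)$
at scale $X$, of which each $f$ gives a solution $y$ by \eqref{eq:factor}
and \eqref{eq:taylor}.

Consider a vector of $T_y$ of norm at most $1$. It consists of a polynomial
$g\in\Z[x]$ of degree at most $n-2$, polynomials $\dot q_e\in\Z[x]$ with
$\deg\dot q_e<\deg q_e$, and Gaussian integers $\dot m_j$. The linearization
of \eqref{eq:factor} holds exactly, since an integer of absolute value at
most $1/2$ is zero. It reads
\[
 \frac{g'}{f'}=\sum_e\frac{e\,\dot q_e}{q_e}.
\]
The right side has only simple poles, so $g$ satisfies (ii). By the
uniqueness of partial fractions, $g$ determines every $\dot q_e$.

The linearization of \eqref{eq:taylor} bounds the Taylor coefficients of
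$g+R_j\dot m_jf'$ at $R_jm_j$, and gives
\[
 \sup_{D_j}|g+R_j\dot m_jf'|\ll c_j.
\]
So $g$ satisfies (i) for some $\kappa$ depending only on $n$. Since
$R_j\sup_{D_j}|f'|\gg c_j$ by \eqref{eq:derivative}, each $g$ allows only
$O(1)$ values of $\dot m_j$.

We have shown that $N(T_y)\ll|\TT_\kappa(f)|$. The theorem follows from
Propositions~\ref{prop:linearize} and~\ref{prop:tangent}.
\end{proof}

\section{The asymptotic formulas}\label{sec:asymptotic}

Put $W=2+3+\cdots+n$ and $Y_0=X^{1/(n(n-1))}$, so that
$Y_0^W=X^{1/2+1/n}$. For $B\geq1$, Theorem~\ref{thm:tail} says that
\begin{equation}\label{eq:tail}
 \#\{\text{classes}:|\Disc f|\leq X,\ H(f)>BY_0\}
 \ll Y_0^WX^\epsilon\bigl(B^{-1}+X^{-1/(2n)}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~$\ref{thm:polys}$]
Let $C_n(B)$ be the volume of the part of the region defining $C_n$ on which
$H\leq B$. Every class has a unique member with $0\leq a_1<n$. For fixed
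$a_1$, the affine map $(a_2,\ldots,a_n)\mapsto(b_2,\ldots,b_n)$ preserves
volume, and $H(f)\leq BY_0$ implies $|a_i|\ll(BY_0)^i$. Davenport's lemma
\cite{Davenport} counts the lattice points in a bounded semialgebraic region
of bounded complexity by its volume, with an error controlled by the volumes
of its proper coordinate projections. It gives
\begin{equation}\label{eq:davenport}
 \#\{\text{classes}:|\Disc f|\leq X,\ H(f)\leq BY_0\}
 =nC_n(B)Y_0^W+O\bigl((BY_0)^{W-2}\bigr).
\end{equation}
The polynomials of discriminant zero are absorbed in the error term, since
for them the other coefficients leave at most $n-1$ values of $a_n$.

Apply \eqref{eq:davenport} at $B$ and at $2B$, choosing $X$ so that
$Y_0=B^W$. Comparison with \eqref{eq:tail} gives
$C_n(2B)-C_n(B)\ll B^{-1+\epsilon}$. Hence $C_n$ is finite, and
$C_n-C_n(B)\ll B^{-1+\epsilon}$.

For arbitrary $X$, add \eqref{eq:tail} and \eqref{eq:davenport} with
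$B=Y_0^{2/(W-1)}=X^\delta$. Since $\delta\leq1/(2n)$, every error term is
$O(Y_0^WX^{-\delta+\epsilon})$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:index}$]
Suppose that $D_K\leq X$ and $[\OK:\Z[\theta]]\leq D_K^\eta$. The minimal
polynomial of $\theta$ then has absolute discriminant at most $X^{1+2\eta}$.
By Theorem~\ref{thm:polys}, there are $O(X^{(1+2\eta)(1/2+1/n)})$ such
fields. Bhargava, Shankar, and Wang \cite{BSW2} proved that there are
$\gg X^{1/2+1/(n-1)}$ fields of degree $n$ with $D_K\leq X$. The first
exponent is smaller than the second precisely when
$\eta<1/((n-1)(n+2))$.
\end{proof}

Call a monic polynomial $f$, or its class, \emph{maximal} if $f$ is
irreducible and $\Z[x]/(f)$ is the ring of integers of its fraction field.
We need two facts about monic integer polynomials of degree $n$, ordered by
$\max_i|a_i|^{1/i}$. First, maximality at a prime $p$ depends only on $f$
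modulo $p^2$, and has density $1-p^{-2}$ by a theorem of Lenstra
\cite[Proposition~3.5]{ABZ}. Second, the maximal polynomials have density
$\zeta(2)^{-1}$ \cite[Theorem~1.2]{BSW1}.

\begin{proof}[Proof of Theorem~$\ref{thm:fields}$]
Fix $B>1$, and let $\mathcal B$ be the set of classes with
\[
 H(f)\leq BY_0,\qquad X/B\leq|\Disc f|\leq X.
\]
As in \eqref{eq:davenport}, we have $|\mathcal B|\sim nC_n'(B)Y_0^W$, where
$C_n'(B)$ is a volume that tends to $C_n$ as $B\to\infty$.

We first count the maximal classes in $\mathcal B$. Fix $M\geq2$. For given
$a_1$, the density of the $(a_2,\ldots,a_n)$ for which $f$ is maximal at all
$p\leq M$ depends only on $a_1$ modulo $n$, by translation. Its average over
$0\leq a_1<n$ is therefore $\prod_{p\leq M}(1-p^{-2})$. By Davenport's lemma
in residue classes, this is also the limiting proportion of such classes in
$\mathcal B$.

By the two facts above, the polynomials that are maximal at all $p\leq M$
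but are not maximal have density $O(1/M)$. Each class in $\mathcal B$ has
$\gg Y_0$ members with $\max_i|a_i|^{1/i}\ll_BY_0$, and this box contains
$O_B(Y_0^{W+1})$ polynomials. Hence at most $(O_B(1/M)+o(1))Y_0^W$ classes in
$\mathcal B$ are of this kind. Letting $M\to\infty$, we find that the number
of maximal classes in $\mathcal B$ is
\begin{equation}\label{eq:maximal}
 \bigl(nC_n'(B)\zeta(2)^{-1}+o(1)\bigr)Y_0^W.
\end{equation}

Next, suppose that two maximal classes in $\mathcal B$ define the same field
$K$. Then $\OK=\Z[\theta]=\Z[\theta']$, where, after translation, all
conjugates of $\theta$ and $\theta'$ are $O_B(Y_0)$. Write $\theta'$ as a
polynomial in $\theta$ of degree $k$, with $1\leq k\leq n-1$. Replacing
$\theta^k$ by $\theta'$ in the basis $1,\theta,\ldots,\theta^{n-1}$ gives $n$
independent elements of $\OK$. Hadamard's inequality yields
\[
 X^{1/2}\ll_BD_K^{1/2}\ll_BY_0^{n(n-1)/2-(k-1)}=X^{1/2}Y_0^{1-k}.
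\]
For large $X$ this forces $k=1$, and so $\theta'\in\pm\theta+\Z$. Each field
thus comes from at most two maximal classes in $\mathcal B$. The number of
monogenic fields is therefore at least half of \eqref{eq:maximal}.

Conversely, a monogenic field with $D_K\leq X$ comes from the maximal
classes of some $f(x)$ and of $(-1)^nf(-x)$. These are distinct unless
$b_3=0$, which holds for only $o(Y_0^W)$ classes in $\mathcal B$. By
Theorem~\ref{thm:polys}, the number of classes outside $\mathcal B$ with
$|\Disc f|\leq X$ is
\[
 \bigl(nC_n-nC_n'(B)+o(1)\bigr)Y_0^W.
\]
The number of monogenic fields exceeds half of \eqref{eq:maximal} by at most
this quantity. Letting $B\to\infty$ completes the proof.
\end{proof}

The same question can be asked of binary forms. Is the number of
$\mathrm{GL}_2(\Z)$-classes of irreducible integral forms of degree $n$ and
absolute discriminant at most $X$ of order $X^{1/2+1/(n-1)}$?
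Proposition~\ref{prop:linearize} applies there too. However, the leading
coefficient enters the product of the critical values, and our bound for the
tangent vectors does not by itself answer the question.

\end{document}
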